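\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newcommand{\EE}{{\mathcal E}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\BE}{{\mathbb E}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\fch}{{\mathbf 1}}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Absolute continuity and energy image density]{Absolute continuity condition, energy image density and Poisson equation with measure data}
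\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the Hunt process of an arbitrary symmetric regular Dirichlet form and let $u$ be an $\BR^d$-valued map with components in its domain. We prove that for quasi every starting point and every $t>0$ the law of $u(X_t)$, restricted to the event that the local carr\'e du champ matrix of $u$ is invertible at $X_t$, is absolutely continuous. This is a pointwise strengthening of the energy image density property, conjectured by Bouleau and Hirsch and recently proved by Eriksson-Bique and Murugan, and we obtain a new proof of that property as well. It follows that the absolute continuity condition, which is assumed in the theory of the Poisson equation with measure data, holds quasi everywhere for all symmetric jump-diffusions on $\BR^d$ with almost everywhere invertible diffusion matrix. We also remove this condition from the reconstruction formula for the concentrated part of the data.
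\end{abstract}

\maketitle

\noindent{\sc MSC-Classification}: 31C25, 60J46, 60G30, 35R06.

\section{Introduction}
\label{sec1}

Let $D\subset\BR^d$ be a bounded open set, $a$ be a measurable field of symmetric matrices and $\mu$ be a bounded signed measure on $D$. Consider the problem
\begin{equation}
\label{eq1.1}
-\operatorname{div}(a\nabla w)=\mu\quad\mbox{in }D,\qquad w|_{\partial D}=0.
\end{equation}
If $a$ is bounded and uniformly elliptic, then $w$ is obtained by integrating the Green function against $\mu$ (see \cite{LSW}). Klimsiak and Rozkosz \cite{KR} showed how to recover from $w$ the part $\mu_c$ of $\mu$ which is carried by a set of zero capacity. Let $X$ be the associated Markov process, $R$ its potential operator and $P_V$ the Poisson kernel of $V\subset D$. Their reconstruction formula reads
\begin{equation}
\label{eq1.2}
\lim_{n\to\infty}\sup_V\int\rho\,P_V(|w|-n)^+\,dm=\int R\rho\,d|\mu_c|,
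\end{equation}
where $m$ is the reference measure and $\rho$ is a weight. Thus $\mu_c=0$ exactly when $w(X)$ is of Doob's class (D). These results are proved in \cite{KR} for general transient symmetric Dirichlet forms whose transition function satisfies the {\em absolute continuity condition}
\begin{equation}
\label{eq1.3}
P_t(x,\cdot)\ll m,\quad t>0.
\end{equation}

Without \eqref{eq1.3} there is no Green function, and the potential of $\mu$ is in general only a measure. For rough coefficients the existence of the Green function is usually derived from quantitative hypotheses, such as weighted Sobolev inequalities or integrability of $a^{-1}$ (see \cite{CW,CMM}). In infinite dimensions \eqref{eq1.3} fails already for the Ornstein--Uhlenbeck process, and one can only hope that finite-dimensional functionals of $X_t$ have densities. One would therefore like to know whether non-degeneracy alone makes the laws of a symmetric Markov process absolutely continuous. We show that it does, on any state space.

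Let $(\EE,\FF)$ be a symmetric regular Dirichlet form on $L^2(E;m)$, possibly with jumps and killing. For $u=(u^1,\dots,u^d)\in\FF^d$ let $S_u$ be the set on which the carr\'e du champ matrix of $u$, computed from the strongly local part of $\EE$, is invertible. Let $\nu_u$ be the restriction to $S_u$ of the local energy measure of $u$ (see Section \ref{sec2}). Our main result (Theorem \ref{th5.2}) says that there is a single exceptional set $N$ such that
\begin{equation}
\label{eq1.4}
\BP_x\big(X_t\in S_u,\ u(X_t)\in dy\big)\ll dy\qquad\mbox{for all }x\notin N,\ t>0.
\end{equation}
The same is true of the expected occupation measure of $u(X)$ taken with respect to the additive functional of $\nu_u$. The latter statement has content also on fractals, where the energy measures may be singular with respect to $m$. The theorem has a dual form: one can write $\nu_u=\int\nu^y\,dy$ with $\nu^y$ carried by $\{u=y\}$, and for a.e.\ $y$ the potential of $\nu^y$ is a function.

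For comparison, recall the {\em energy image density property}
\begin{equation}
\label{eq1.5}
\nu_u(u\in dy)\ll dy.
\end{equation}
It was proved by Bouleau \cite{B} for $d=1$, and by Bouleau and Hirsch on the Wiener space (see \cite{BH2}). Its validity in general was conjectured in 1986 in \cite{BH}. Eriksson-Bique and Murugan \cite{EM} settled the conjecture by using the structure theorem of De Philippis and Rindler \cite{DR}. Property \eqref{eq1.5} shows that the laws in \eqref{eq1.4} become absolutely continuous after averaging over $x$. It does not exclude that each of them is singular, with a null set depending on $x$. Nor can one appeal to stochastic calculus. Krylov's estimate \cite[Chapter 2]{Kr} concerns occupation measures of semimartingales, and $u(X)$ need not be a semimartingale. At a fixed time even a uniformly non-degenerate It\^o process can have a singular law (Fabes and Kenig \cite{FK}). We know of no published result of the form \eqref{eq1.4} for general Dirichlet forms. Our argument uses neither \cite{EM} nor \cite{DR}, and it yields \eqref{eq1.5} on the way.

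Our second result (Theorem \ref{th5.4}, Example \ref{ex7.1}) is obtained by taking for $u$ a system of coordinates. It applies, for instance, to every regular Dirichlet form on $L^2(D;m)$ whose domain contains $C_c^\infty(D)$ and which is given there by
\[
\EE(f,f)=\int a\nabla f\cdot\nabla f\,dm+\iint(f(x)-f(y))^2\,J(dx,dy)+\int f^2\,d\kappa.
\]
For such forms
\begin{equation}
\label{eq1.6}
\det a>0\quad m\mbox{-a.e.}\qquad\Longrightarrow\qquad\mbox{\eqref{eq1.3} holds for quasi every }x.
\end{equation}
No condition is imposed on $a^{-1}$, $m$, $J$ or $\kappa$. The exceptional set cannot be removed (Example \ref{ex7.2}).

Our third result (Theorem \ref{th6.3}) is that \eqref{eq1.2} holds in every transient regular Dirichlet space as soon as the potential of $|\mu|$ is a function. The first two results provide such measures.

The proof of \eqref{eq1.4} is based on entropy. The conditional laws of $u(X_T)$ form a martingale. By the Cram\'er--Rao inequality, their relative entropy with respect to the Gaussian laws with the same first two moments is controlled by the quadratic variation of the conditional covariance $V_s=P_s(uu^*)-P_su(P_su)^*$ (Section \ref{sec4}). In Section \ref{sec3} we prove that for diffusions symmetry forces
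\begin{equation}
\label{eq1.7}
\int_0^1s^{-2}\EE(V_s,V_s)\,ds<\infty
\end{equation}
whenever $u$ and its gradient are bounded. Here we use the recent weak type estimate for Riesz transforms \cite{OSS,CJLL,BHV}. In Section \ref{sec5} we reach the general case by changing time and replacing jumps by intervals. Section \ref{sec6} is devoted to the Poisson equation, and Section \ref{sec7} to examples.

\section{Preliminaries}
\label{sec2}

We write $\ell$ for the Lebesgue measure on $\BR^d$, $v^*$ for the transpose of $v$, and $|\cdot|$ for the Euclidean norm of vectors and matrices. The letter $c$ stands for constants which may change from line to line. We often use Hardy's inequality
\begin{equation}
\label{eq2.1}
\int_0^\infty\Big(\frac1s\int_0^sF(r)\,dr\Big)^ps^\alpha\,ds\le c\int_0^\infty F(s)^ps^\alpha\,ds,\qquad F\ge0,\ p>1,\ \alpha<p-1.
\end{equation}
We also use the following consequence of the measurable Lebesgue decomposition. If $K$ is a finite kernel between standard Borel spaces equipped with $\sigma$-finite measures $m_1,m_2$, then the set $\{x:K(x,\cdot)\not\ll m_2\}$ is measurable. It is $m_1$-null if and only if $m_1(dx)K(x,dy)\ll m_1\otimes m_2$.

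\subsection{Dirichlet forms.}
Our terminology is that of \cite{CF,FOT}. Let $E$ be a locally compact separable metric space, $m$ be a Radon measure of full support and $(\EE,\FF)$ be a symmetric regular Dirichlet form on $L^2(E;m)$ with generator $L$. We write $(f,g)=\int fg\,dm$, $\EE(f)=\EE(f,f)$ and $\EE_1=\EE+(\cdot,\cdot)$. Elements of $\FF$ are represented by finite Borel quasi-continuous versions. All functions vanish at the cemetery point $\partial$.

By the Beurling--Deny formula,
\begin{equation}
\label{eq2.2}
\EE(f)=\frac12\mu^c_{\langle f\rangle}(E)+\iint(f(x)-f(y))^2\,J(dx,dy)+\int f^2\,d\kappa,\quad f\in\FF.
\end{equation}
The measures $\mu^c_{\langle f\rangle}$, $\kappa$ and the marginals of $J$ charge no exceptional set. The measures $\mu^c_{\langle f,g\rangle}$ obey the chain rule, and $\mu^c_{\langle f\rangle}(\{f=0\})=0$ (see \cite[Sections 3.2, 4.5]{FOT}, \cite[Section 4.3]{CF}).

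For $u\in\FF^d$ we put $\nu=\sum_i\mu^c_{\langle u^i\rangle}$, fix a Borel version $\gamma_u$ of the matrix $[d\mu^c_{\langle u^i,u^j\rangle}/d(m+\nu)]$, and set
\[
S_u=\{\det\gamma_u>0\},\qquad\nu_u=\fch_{S_u}\cdot\nu.
\]
The measure $\nu_u$ is finite and smooth. Since the trace of $\gamma_u$ equals $d\nu/d(m+\nu)$,
\begin{equation}
\label{eq2.3}
\fch_{S_u}\cdot m\ll\nu_u.
\end{equation}

\subsection{Symmetric semigroups.}
Two classical theorems will be needed. They hold for every symmetric sub-Markovian semigroup $P_t=e^{tL}$ on a $\sigma$-finite measure space. The first is the maximal inequality (see \cite[Chapter III]{St}, \cite{C})
\begin{equation}
\label{eq2.4}
\big\|\sup_{t\in\mathbb Q,\,t>0}|P_tf|\big\|_2\le c\|f\|_2.
\end{equation}
The second is Cowling's multiplier theorem \cite{C}, which we need for $p=4$. If $L$ is injective and $\psi$ is bounded and holomorphic in the sector $\{|\arg z|<\pi/3\}$, then
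\begin{equation}
\label{eq2.5}
\|\psi(-L)f\|_4\le c\,\sup|\psi|\,\|f\|_4,\quad f\in L^2\cap L^4.
\end{equation}

\subsection{Markov processes.}
We fix a Hunt process $(X,\BP_x)$ associated with $\EE$. Its lifetime, transition function and resolvent are denoted by $\zeta$, $P_t$ and $R_\alpha$. If $f\in L^2$ is Borel and nonnegative, then $P_tf$ and $R_1f$ are quasi-continuous. In particular, $P_tf=0$ q.e.\ if $f=0$ a.e. Every exceptional set is contained in a Borel properly exceptional set, that is, in an $m$-null set which $X$ does not visit when started outside it (see \cite[Theorems 4.1.1, 4.2.3]{FOT}). The positive continuous additive functional $A^\eta$ of a smooth measure $\eta$ satisfies the Revuz formula \cite[Theorem 5.1.3]{FOT}
\begin{equation}
\label{eq2.6}
\BE_{g\cdot m}\int_0^\infty e^{-\alpha t}f(X_t)\,dA^\eta_t=\int f\,R_\alpha g\,d\eta,\qquad f,g\ge0,\ \alpha\ge0.
\end{equation}

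Part (ii) of the next lemma is Fukushima's argument (cf.\ \cite[Theorem 4.2.4]{FOT}) applied to a single initial measure.

\begin{lemma}
\label{lem2.1}
\begin{enumerate}
\item[(i)] If $B$ is a Borel set with $m(B)=0$, then for q.e.\ $x$ we have $P_t(x,B)=0$ for all $t>0$.
\item[(ii)] If $\eta$ is a finite measure with $\eta R_1\ll m$, then $\eta P_t\ll m$ for all $t>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Take open sets $O_k\supset B$ with $m(O_k)\to0$. Put $f_k=\sup_{r\in\mathbb Q,\,r>0}P_r\fch_{O_k}$ and $f=\inf_kf_k$. By \eqref{eq2.4}, $f=0$ a.e. Right continuity of $X$ and Fatou's lemma give $P_t\fch_{O_k}\le f_k$ everywhere for every $t>0$. Hence $P_{t+1/n}\fch_B\le P_{1/n}f$ for all $t>0$, $n\ge1$, and the right-hand side vanishes q.e.

(ii) Let $m(B)=0$ and let $N$ be a properly exceptional set containing $\{P_{t/2}\fch_B>0\}$. Since $\eta R_1(N)=0$, there is $s<t/2$ with $\eta P_s(N)=0$. Then $\eta P_{t/2}(N)=0$, and so $\eta P_t(B)=0$.
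\end{proof}

\subsection{Local structures.}
In Sections \ref{sec3} and \ref{sec4} no topology is needed. There the symbols $E,m,\EE,\FF,L,P_t$ refer to the following setting.

\begin{definition}
A {\em local structure} consists of a finite measure $m$ on a standard Borel space $E$, a symmetric Dirichlet form $(\EE,\FF)$ on $L^2(E;m)$ and a nonnegative symmetric bilinear map $\Gamma:\FF\times\FF\to L^1(E;m)$ with the following properties, in which $\Gamma(f)=\Gamma(f,f)$.
\begin{enumerate}
\item[(a)] $\EE(f,g)=\frac12\int\Gamma(f,g)\,dm$, and $\EE(f)=0$ only for $f=0$.
\item[(b)] If $\Phi\in C^1(\BR^k)$ has bounded gradient and $\Phi(0)=0$, then for $f\in\FF^k$ and $g\in\FF$ we have $\Phi(f)\in\FF$ and $\Gamma(\Phi(f),g)=\sum_i\partial_i\Phi(f)\Gamma(f^i,g)$.
\item[(c)] $\Gamma(f)=0$ a.e.\ on $\{f=0\}$.
\end{enumerate}
\end{definition}

\section{Conditional variance and its properties}
\label{sec3}

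In this section we fix a local structure and a bounded real function $u\in\FF$ such that $\gamma:=\Gamma(u)\le1$. For $s>0$ we put
\[
u_s=P_su,\qquad b_s=Lu_s,\qquad g_s=\Gamma(u_s),\qquad V_s=P_s(u^2)-u_s^2.
\]
By the spectral theorem, $b_s$ belongs to the domain of $L$ and $\int_0^\infty\|b_s\|_2^2\,ds=\EE(u)/2$. Moreover,
\begin{equation}
\label{eq3.1}
\int\Gamma(u_s,\phi)\,dm=-2(b_s,\phi),\quad\phi\in\FF.
\end{equation}

\subsection{Square functions.}
The first lemma is a dual form of the weak type $(1,1)$ estimate for the Riesz transform, and it is not new. The method is due to Ouyang, Spector and Stockdale \cite{OSS}. It was extended to manifolds and local Dirichlet forms in \cite{CJLL,BHV}, and the underlying decomposition goes back to Brezis and Strauss \cite{BS}. We include the short proof.

\begin{lemma}
\label{lem3.1}
$(-L)^{1/2}u\in L^4$.
\end{lemma}
\begin{proof}
The operator $A=1+(-L)^{1/2}$ has domain $\FF$, and by subordination $e^{-tA}$ is sub-Markovian. Put $Tf=\Gamma(u,A^{-1}f)$ for $f\in L^2$. Since $|Tf|^2\le\Gamma(A^{-1}f)$, we have $\|Tf\|_2^2\le2\|f\|_2^2$.

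Given $\lambda>0$, let $v$ minimize $\frac12\|A^{1/2}v\|_2^2+\lambda\|v\|_1-(f,v)$. As $\|\cdot\|_1$ is continuous on $L^2$, the sum rule for subdifferentials shows that $v\in\FF$ and
\[
f=Av+f_0,\qquad|f_0|\le\lambda,\qquad f_0=\lambda\sgn v\quad\mbox{on }\{v\ne0\}.
\]
We have $\|v-tAv\|_1=\|e^{-tA}v\|_1+o(t)\le\|v\|_1+o(t)$. Taking the right derivative at $t=0$ we get
\[
\int_{\{v=0\}}|Av|\,dm\le\int_{\{v\ne0\}}\sgn(v)Av\,dm.
\]
Hence $(\sgn f_0,Av)\ge0$, so $\|f_0\|_1\le\|f\|_1$. By (c), $Tf=Tf_0$ on $\{v=0\}$. Therefore
\[
m(|Tf|>\lambda)\le m(v\ne0)+2\lambda^{-2}\|f_0\|_2^2\le3\lambda^{-1}\|f\|_1.
\]
By the Marcinkiewicz theorem, $\|Tf\|_1\le c\|Tf\|_{4/3}\le c\|f\|_{4/3}$. On the other hand,
\[
\frac12\int Tf\,dm=\EE(u,A^{-1}f)=\big((-L)^{1/2}u-u+A^{-1}u,\,f\big).
\]
Since $u$ and $A^{-1}u$ are bounded, the lemma follows by duality.
\end{proof}

\begin{lemma}
\label{lem3.2}
The function $H=\int_0^\infty b_s^2\,ds$ belongs to $L^2$, and
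\[
\int_0^\infty s\|b_s\|_4^4\,ds<\infty,\qquad\int_0^\infty(b_s^2,g_s)\,ds<\infty.
\]
\end{lemma}
\begin{proof}
Put $f=(-L)^{1/2}u$, $\psi(z)=z^{1/2}e^{-z}$ and $\beta_s=\psi(-sL)f=-\sqrt s\,b_s$. The sum $\sum_{k\in\mathbb Z}|\psi(2^kz)|$ is bounded in $\{|\arg z|<\pi/3\}$. Let $\varepsilon_k$ be independent symmetric signs. By \eqref{eq2.5} and Lemma \ref{lem3.1}, applied first to finite sums,
\[
\Big\|\sum_k\beta_{2^k\theta}^2\Big\|_2^2\le\BE\Big\|\sum_k\varepsilon_k\beta_{2^k\theta}\Big\|_4^4\le c\|f\|_4^4,\qquad\theta\in[1,2].
\]
Integration with respect to $d\theta/\theta$ shows that $H\in L^2$ and $\int_0^\infty s\|b_s\|_4^4\,ds<\infty$. For $z_s=u_s-u=\int_0^sb_r\,dr$, inequality \eqref{eq2.1} now gives
\begin{equation}
\label{eq3.2}
\int_0^\infty\big(s^{-2}\|z_s\|_2^2+s^{-3}\|z_s\|_4^4\big)\,ds<\infty.
\end{equation}

Put $I_1(s)=(b_s^2,\Gamma(b_s))$, $I_2(s)=(z_s^2,g_s)$ and $\chi_n(x)=n\tanh(x/n)$. From the identity $\int\Gamma(b_s,\chi_n^3(b_s))\,dm=-2(Lb_s,\chi_n^3(b_s))$, Fatou's lemma and \eqref{eq2.5} we obtain
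\[
I_1(s)\le\|b_s\|_4^3\,\|LP_{s/2}b_{s/2}\|_4\le cs^{-1}\|b_{s/2}\|_4^4.
\]
Hence $\int_0^\infty s^2I_1(s)\,ds<\infty$. Next observe that
\[
\Gamma(u_s,z_s)=g_s-\Gamma(u_s,u)\ge(g_s-1)/2.
\]
Taking $\phi=z_s^3$ in \eqref{eq3.1} we therefore get $I_2(s)\le\|z_s\|_2^2+2\|z_s\|_4^3\|b_s\|_4$. By \eqref{eq3.2} and H\"older's inequality, $\int_0^\infty s^{-2}I_2(s)\,ds<\infty$. Finally, taking $\phi=\chi_n^2(b_s)z_s$ and letting $n\to\infty$ we get
\[
(b_s^2,g_s)\le\|b_s\|_2^2+4\|b_s\|_4^3\|z_s\|_4+4\big(I_1(s)I_2(s)\big)^{1/2}.
\]
By the preceding bounds and H\"older's inequality, each term on the right is integrable over $(0,\infty)$.
\end{proof}

\subsection{Energy of the variance.}
Set
\[
a_s=4\int_0^sP_{s-r}(b_r^2)\,dr.
\]
Clearly
\begin{equation}
\label{eq3.3}
0\le P_ta_s\le a_{s+t},\qquad\lim_{s\to0}\|a_s\|_1=0.
\end{equation}

\begin{proposition}
\label{prop3.3}
We have $\int_0^1s^{-2}\EE(V_s)\,ds<\infty$. Furthermore, there are functions $e_s\in L^2$ such that
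\begin{equation}
\label{eq3.4}
|s^{-1}V_s-P_s\gamma|\le a_s+|e_s|,\quad s\in(0,1],\qquad\int_0^1\|e_s\|_2^2\,\frac{ds}s<\infty.
\end{equation}
\end{proposition}
\begin{proof}
We first derive a formula for $\partial_sV_s$. Let $\phi\in\FF$ be bounded. By \eqref{eq3.1} and the chain rule, the derivative of $r\mapsto(u_r^2,P_{s-r}\phi)$ equals $-(g_r,P_{s-r}\phi)$. Hence
\begin{equation}
\label{eq3.5}
(V_s,\phi)=\int_0^s(g_r,P_{s-r}\phi)\,dr.
\end{equation}
The map $r\mapsto g_r\in L^1$ is of class $C^1$ on $(0,\infty)$ and tends to $\gamma$ as $r\to0$. Using \eqref{eq3.1} with the test function $\chi_n(b_r)\phi$ and letting $n\to\infty$ we find that
\[
\frac d{dr}(g_r,\phi)=2\int\phi\,\Gamma(u_r,b_r)\,dm=-4(b_r^2,\phi)-2\int b_r\Gamma(u_r,\phi)\,dm.
\]
The modulus of the last term is at most $(8(b_r^2,g_r)\EE(\phi))^{1/2}$. This term is thus equal to $(k_r,(-L)^{1/2}\phi)$ for a unique $k_r\in L^2$, and $\int_0^\infty\|k_r\|_2^2\,dr<\infty$ by Lemma \ref{lem3.2}. Substituting into \eqref{eq3.5} and applying Fubini's theorem we obtain
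\begin{equation}
\label{eq3.6}
V_s=\int_0^sw_r\,dr,\qquad w_s=P_s\gamma-a_s+\eta_s,\qquad\eta_s=\int_0^s(-L)^{1/2}P_{s-r}k_r\,dr.
\end{equation}

We now show that $w\in L^2(0,1;\FF)$. By the spectral theorem, $\int_0^\infty\EE(P_s\gamma)\,ds\le\|\gamma\|_2^2$. The spectral theorem and Young's inequality for convolution with $\lambda e^{-\lambda s}$ give
\[
\int_0^\infty\EE(\eta_s)\,ds\le\int_0^\infty\|k_s\|_2^2\,ds.
\]
Moreover, $s^{-1/2}\|\eta_s\|_2\le\int_0^1(1-\theta)^{-1/2}\|k_{\theta s}\|_2\,d\theta$, so by Minkowski's inequality,
\begin{equation}
\label{eq3.7}
\int_0^\infty\|\eta_s\|_2^2\,\frac{ds}s\le\pi^2\int_0^\infty\|k_s\|_2^2\,ds.
\end{equation}
To treat $a$, put $H^*=\sup_{t\in\mathbb Q,\,t>0}P_tH$ and $B(s)=\sqrt s\,\|b_s\|_4^2$. By Lemma \ref{lem3.2} and \eqref{eq2.4}, $H^*\in L^2$ and $B\in L^2(0,\infty)$. We have
\[
a_s\le4H^*+4\int_0^s(P_{s-r}-P_s)(b_r^2)\,dr,\qquad\|P_{s-r}-P_s\|_{L^2\to L^2}\le1\wedge\frac r{s-r}\le\frac{2r}s.
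\]
Consequently, by \eqref{eq2.1},
\[
\int_0^\infty(a_s,b_s^2)\,ds\le4(H^*,H)+8\int_0^\infty B(s)\,\frac1s\int_0^sB(r)\,dr\,ds<\infty.
\]
Apply the energy identity for the inhomogeneous heat equation with the source $4(b_s^2\wedge n)$, and let $n\to\infty$. By lower semicontinuity,
\[
\frac12\|a_t\|_2^2+\int_0^t\EE(a_s)\,ds\le4\int_0^\infty(a_s,b_s^2)\,ds,\quad t>0.
\]
Thus $w\in L^2(0,1;\FF)$, and the first assertion follows from \eqref{eq3.6} and \eqref{eq2.1}.

For the second assertion put
\[
e_s=\frac1s\int_0^s\big(w_r-P_{s-r}w_r+P_{s-r}\eta_r\big)\,dr.
\]
By \eqref{eq3.6}, $s^{-1}V_s-P_s\gamma=e_s-s^{-1}\int_0^sP_{s-r}a_r\,dr$. Together with \eqref{eq3.3} this gives the inequality in \eqref{eq3.4}. Since $\|f-P_tf\|_2^2\le t\EE(f)$ for $f\in\FF$,
\[
s^{-1/2}\|e_s\|_2\le\frac1s\int_0^s\big(\EE(w_r)^{1/2}+r^{-1/2}\|\eta_r\|_2\big)\,dr.
\]
The right-hand side belongs to $L^2(0,1)$ by \eqref{eq3.7} and \eqref{eq2.1}.
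\end{proof}

\section{Absolute continuity by means of entropy}
\label{sec4}

\subsection{An inequality for martingales.}
Entropic comparison of the terminal value of a martingale with a Gaussian vector was used by Eldan, Mikulincer and Zhai \cite{EMZ}, who rely on Girsanov's theorem. We need a different bound, which involves only the increments of the conditional covariance.

Let $(\GG_j)_{0\le j\le n}$, $n\ge1$, be a filtration on a probability space and let $Y$ be a bounded $\GG_n$-measurable random vector in $\BR^d$. Put
\[
Z_j=\BE[Y|\GG_j],\qquad C_j=\BE[YY^*|\GG_j]-Z_jZ_j^*,
\]
and write $\Delta Z_j=Z_{j+1}-Z_j$, $\Delta C_j=C_{j+1}-C_j$. Given numbers $\lambda_0,\dots,\lambda_{n-1}>0$, let $\tau$ be the first $j<n$ for which the inequality $C_j\ge\lambda_jI$ fails, and let $\tau=n$ if there is no such $j$. Let $G$ be a standard Gaussian vector independent of $\GG_n$.

\begin{lemma}
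\label{lem4.1}
Let $\varepsilon>0$ and let $O$ be a random subset of $\BR^d$ whose graph is $\GG_0\otimes\mathcal B(\BR^d)$-measurable. Then
\[
\BP(\tau=n,\ Y+\sqrt\varepsilon\,G\in O)\le(2\pi\lambda_0)^{-d/2}\,\BE\ell(O)+\Big(\sum_{j<n}\BE Q_j\Big)^{1/2},
\]
where
\[
Q_j=\frac{|\Delta C_j|^2}{(\lambda_j+\varepsilon)^2}+\frac{|\Delta C_j|^4}{\varepsilon^4}+\frac{|\Delta Z_j|^4}{\varepsilon^2}.
\]
\end{lemma}
\begin{proof}
Let $p_n$ be the random Gaussian density with mean $Z_\tau$ and covariance $C_\tau+\varepsilon I$. Define $p_j=\BE[p_n|\GG_j]$ by means of a regular conditional law of $(Z_\tau,C_\tau)$. Since $Z$ and $C+ZZ^*$ are martingales, $p_j$ has mean $Z_{j\wedge\tau}$ and covariance $C_{j\wedge\tau}+\varepsilon I$. These densities and their convex combinations have uniform Gaussian tails, and their logarithms are bounded in modulus by $c(1+|y|^2)$. This justifies the computations below. For such a density $p$ with covariance $\Sigma$, let $q$ be the Gaussian density with the same mean and covariance, and put
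\[
\NN(p)=\int p\log\frac pq\,dy=\int p\log p\,dy+\frac12\log\det(2\pi e\Sigma).
\]

Fix $j$ and work on the event $\{j<\tau\}$. The density $p^\theta=(1-\theta)p_j+\theta p_{j+1}$ has mean $z_\theta=Z_j+\theta\Delta Z_j$ and covariance
\[
\Sigma_\theta=C_j+\varepsilon I+\theta\Delta C_j+\theta(1-\theta)\Delta Z_j\Delta Z_j^*.
\]
The function $F(\theta)=\NN(p^\theta)$ is of class $C^1$ on $[0,1]$, and
\[
F'(0)=\int(p_{j+1}-p_j)\log(p_j/q_j)\,dy.
\]
For $\theta\in(0,1)$,
\[
F''(\theta)=\int\frac{(p_{j+1}-p_j)^2}{p^\theta}\,dy-\Delta Z_j^*\Sigma_\theta^{-1}\Delta Z_j-\frac12\big|\Sigma_\theta^{-1/2}\Sigma_\theta'\Sigma_\theta^{-1/2}\big|^2.
\]
With $v=\Sigma_\theta^{-1}\Delta Z_j$, the Cauchy--Schwarz inequality gives
\[
(v\cdot\Delta Z_j)^2=\Big(\int v\cdot(y-z_\theta)(p_{j+1}-p_j)\,dy\Big)^2\le(v\cdot\Delta Z_j)\int\frac{(p_{j+1}-p_j)^2}{p^\theta}\,dy.
\]
This is the Cram\'er--Rao inequality. It shows that the first two terms of $F''$ have a nonnegative sum. Since $|\Sigma'_\theta|\le|\Delta C_j|+|\Delta Z_j|^2$, it follows that
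\[
F(1)-F(0)-F'(0)\ge-\frac12\sup_\theta\|\Sigma_\theta^{-1}\|^2\big(|\Delta C_j|^2+|\Delta Z_j|^4\big),
\]
where $\|\cdot\|$ is the operator norm. We always have $\Sigma_\theta\ge\varepsilon I$. If $|\Delta C_j|\le(\lambda_j+\varepsilon)/2$, then $\Sigma_\theta\ge\frac12(\lambda_j+\varepsilon)I$. Otherwise $|\Delta C_j|^2\le4\varepsilon^{-2}|\Delta C_j|^4$. In both cases
\[
\NN(p_j)\le\NN(p_{j+1})-\int(p_{j+1}-p_j)\log(p_j/q_j)\,dy+2Q_j.
\]
This inequality also holds on $\{j\ge\tau\}$, where $p_{j+1}=p_j$. The integral has mean zero and $\NN(p_n)=0$, so $\BE\NN(p_0)\le2\sum_j\BE Q_j$.

On $\{\tau=n\}$ the function $p_n$ is the conditional density of $Y+\sqrt\varepsilon\,G$ given $\GG_n$. The probability in the lemma is therefore at most
\[
\BE\Big[\fch_{\{\tau>0\}}\int_Op_n\,dy\Big]=\BE\Big[\fch_{\{\tau>0\}}\int_Op_0\,dy\Big].
\]
By Pinsker's inequality, $\int_Op_0\,dy\le\int_Oq_0\,dy+(\NN(p_0)/2)^{1/2}$. As $q_0\le(2\pi\lambda_0)^{-d/2}$ on $\{\tau>0\}$, Jensen's inequality completes the proof.
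\end{proof}

\subsection{Application to local structures.}
Consider a local structure. Multiplying $m$ and $\EE$ by a constant, we may assume that $m(E)=1$. Since $E$ is standard Borel, each $P_t$ is given by a sub-Markov kernel. For $T>0$ and $n\ge1$ put
\[
h=T/n,\qquad s_j=T-jh.
\]
Let $\xi_0,\dots,\xi_n$ be the Markov chain with initial law $m$ and kernel $P_h$, the missing mass being sent to an absorbing point $\partial$. The restriction to $E$ of the law of $\xi_j$ is dominated by $m$. Hence, for $f\in\FF$,
\begin{equation}
\label{eq4.1}
\BE|f(\xi_{j+1})-f(\xi_j)|^2\le2(f,f-P_hf)\le2h\EE(f).
\end{equation}
We also have
\begin{equation}
\label{eq4.2}
\sum_{j<n}\|P_{s_j}f-P_{s_{j+1}}f\|_2^2\le h\int_0^T\|LP_sf\|_2^2\,ds\le h\EE(f).
\end{equation}

\begin{lemma}
\label{lem4.2}
If $f\in\FF$ is bounded, then
\[
\lim_{n\to\infty}\sum_{j<n}\BE|P_{s_{j+1}}f(\xi_{j+1})-P_{s_j}f(\xi_j)|^4=0.
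\]
\end{lemma}
\begin{proof}
For bounded $g\in\FF$ put $\Theta_h(g)=h^{-1}\BE|g(\xi_1)-g(\xi_0)|^4$. Expanding the fourth power and using symmetry we get
\[
\Theta_h(g)\le\frac8h(g^3,g-P_hg)-\frac6h(g^2,g^2-P_hg^2).
\]
As $h\to0$, the right-hand side tends to $8\EE(g^3,g)-6\EE(g^2)$, which is zero by the chain rule. By \eqref{eq4.1},
\[
\Theta_h(g)\le8\Theta_h(g')+16\|g-g'\|_\infty^2\,\EE(g-g').
\]
The set $\{P_sf:0\le s\le T\}$ is uniformly bounded and compact in $\FF$, so $\Theta_h\to0$ uniformly on it. By \eqref{eq4.2}, the sum in the lemma is at most $8T\sup_{s\le T}\Theta_h(P_sf)+32\|f\|_\infty^2h\EE(f)$.
\end{proof}

\begin{proposition}
\label{prop4.3}
Let $u\in\FF^d$ be bounded and $\Gamma(u^i)\le1$, $i=1,\dots,d$. Put $\gamma=[\Gamma(u^i,u^j)]$. Then for every $t>0$ the measure $\Lambda_t$ on $E\times\BR^d$ defined by
\[
\Lambda_t(U\times B)=\int_{\{\det\gamma>0\}}P_t\fch_U\cdot\fch_B(u)\,dm
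\]
is absolutely continuous with respect to $m\otimes\ell$.
\end{proposition}
\begin{proof}
Fix $\delta>0$. It is enough to consider the measures $\Lambda^\delta_t$ obtained by integrating over $\{\gamma\ge8\delta I\}$ instead of $\{\det\gamma>0\}$. Let $\sigma(t)$ be the mass of the singular part of $\Lambda_t^\delta$. The measure $\Lambda^\delta_{t+s}$ is the image of $\Lambda_s^\delta$ under the kernel $P_t$ acting in the first variable. This kernel does not increase mass, and it preserves absolute continuity because $mP_t\le m$. Hence $\sigma$ is nonincreasing, and it suffices to show that $\sigma(T)\to0$ along some sequence $T\to0$.

Put $V_s=P_s(uu^*)-P_su(P_su)^*$, and let $\EE(V_s)$ be the sum of the energies of its entries. We apply Proposition \ref{prop3.3} to the functions $(u^i\pm u^j)/2$ and add up the resulting bounds. By polarization,
\[
\beta(T):=\int_0^Ts^{-2}\EE(V_s)\,ds\to0\quad\mbox{as }T\to0,
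\]
and \eqref{eq3.4} holds for the matrices $V_s,\gamma$ with some scalar functions $e_s$ and $a_s$, the latter satisfying \eqref{eq3.3}. By Fubini's theorem there is $T_0\in(1/2,1)$ such that $\sum_{k\ge0}\|e_{2^{-k}T_0}\|_2^2<\infty$. From now on $T\in\{2^{-k}T_0:k\ge0\}$. Along this sequence
\[
\alpha(T):=\frac2{\delta^2}\sum_{i,j}(\gamma_{ij},\gamma_{ij}-P_T\gamma_{ij})+\frac1\delta\|a_T\|_1+\frac1{\delta^2}\sum_{k\ge0}\|e_{2^{-k}T}\|_2^2\to0.
\]

Let $n$ be a power of $2$. We use Lemma \ref{lem4.1} with the filtration of the chain $\xi$, with $Y=u(\xi_n)$ and $\lambda_j=\delta s_j$. Then $Z_j=P_{s_j}u(\xi_j)$ and $C_j=V_{s_j}(\xi_j)$. We claim that
\begin{equation}
\label{eq4.3}
\BP(\tau<n,\ \gamma(\xi_n)\ge8\delta I)\le3\alpha(T).
\end{equation}
Call an index $i<n$ dyadic if $s_i=2^{-k}T$ for some $k\ge0$. Let $\Omega'$ be the event that $|s_i^{-1}C_i-\gamma(\xi_0)|>3\delta$ for some dyadic $i$. By \eqref{eq3.4}, on $\Omega'$ one of the quantities
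\[
|P_{s_i}\gamma(\xi_i)-\gamma(\xi_0)|,\qquad a_{s_i}(\xi_i),\qquad|e_{s_i}(\xi_i)|
\]
exceeds $\delta$ for some dyadic $i$. The first is the modulus of a martingale with terminal value $\gamma(\xi_n)-\gamma(\xi_0)$. The second is a nonnegative supermartingale by \eqref{eq3.3}. Applying Doob's inequalities to these two and Chebyshev's inequality to the third, we get $\BP(\Omega')\le\alpha(T)$.

Suppose that $\tau=j<n$ and $\gamma(\xi_0)\ge7\delta I$. Let $i\ge j$ be the first dyadic index, so that $s_j<2s_i$. There is a $\GG_j$-measurable unit vector $v$ with $v^*C_jv<\delta s_j<2\delta s_i$. Since $\BE[C_i|\GG_j]\le C_j$, we have $v^*C_iv<4\delta s_i$ with conditional probability at least $1/2$, and in that case $\Omega'$ occurs. Summing over $j$ we obtain
\[
\BP(\tau<n,\ \gamma(\xi_0)\ge7\delta I)\le2\alpha(T).
\]
Since $\BP(|\gamma(\xi_n)-\gamma(\xi_0)|>\delta)\le\alpha(T)$, this proves \eqref{eq4.3}.

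We next let $n\to\infty$ with $T$ and $\varepsilon$ fixed. By Lemma \ref{lem4.2} applied to $u^i$ and $u^iu^k$,
\[
\sum_{j<n}\BE\big(|\Delta Z_j|^4+|\Delta C_j|^4\big)\to0.
\]
By \eqref{eq4.1},
\[
\BE|\Delta C_j|^2\le4h\EE(V_{s_{j+1}})+2\|V_{s_j}-V_{s_{j+1}}\|_2^2,
\]
and the sum over $j$ of the last terms tends to zero by \eqref{eq4.2}. The product rule shows that $s\mapsto\EE(V_s)$ is continuous on $[0,T]$. Consequently,
\[
\limsup_{n\to\infty}\sum_{j<n}\BE Q_j\le4\int_0^T\frac{\EE(V_s)}{(\delta s+\varepsilon)^2}\,ds\le4\delta^{-2}\beta(T).
\]
The law of $(\xi_0,\xi_n)$ does not depend on $n$. Therefore Lemma \ref{lem4.1} and \eqref{eq4.3} show that for every measurable $O\subset E\times\BR^d$ and every $\varepsilon>0$,
\begin{multline*}
\BP\big(\gamma(\xi_n)\ge8\delta I,\ (\xi_0,u(\xi_n)+\sqrt\varepsilon\,G)\in O\big)\\
\le(2\pi\delta T)^{-d/2}(m\otimes\ell)(O)+3\alpha(T)+2\delta^{-1}\beta(T)^{1/2}.
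\end{multline*}
If the sections of $O$ in $\BR^d$ are open, then letting $\varepsilon\to0$ and using Fatou's lemma we may replace the left-hand side by $\Lambda_T^\delta(O)$. Every $m\otimes\ell$-null set is contained in such a set $O$ of arbitrarily small measure, namely in a countable union of rectangles with open second factor. Hence $\sigma(T)\le3\alpha(T)+2\delta^{-1}\beta(T)^{1/2}\to0$.
\end{proof}

\section{Energy image density for general Dirichlet forms}
\label{sec5}

We return to an arbitrary symmetric regular Dirichlet form. In the next proof each possible jump is replaced by an interval, in the way one passes from a graph to its cable system (cf.\ \cite{V}). We also change the reference measure. This alters the semigroup, but not the potentials.

\begin{lemma}
\label{lem5.1}
Let $u\in\FF^d$. The finite measure $\Lambda$ on $E\times\BR^d$ defined by
\[
\Lambda(U\times B)=\int R_1\fch_U\cdot\fch_B(u)\,d\nu_u
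\]
is absolutely continuous with respect to $m\otimes\ell$.
\end{lemma}
\begin{proof}
We may assume that $u$ is bounded. Indeed, replacing $u^i$ by $\arctan u^i$ turns $\nu_u$ into an equivalent measure, and diffeomorphisms preserve $\ell$-null sets.

On $W=E\times(E\cup\{\partial\})$ consider the $\sigma$-finite measure $\hat J=J+(\kappa+m)\otimes\delta_\partial$. By \eqref{eq2.2},
\begin{equation}
\label{eq5.1}
\EE_1(f)=\frac12\mu^c_{\langle f\rangle}(E)+\int_W(f(x)-f(y))^2\,\hat J(dx,dy),\quad f\in\FF.
\end{equation}
Choose a strictly positive $\omega\in L^1(\hat J)$ with $\omega(x,y)\ge2|u(x)-u(y)|^2$, and choose $\rho\in L^1(m)$ with $0<\rho\le1$. Take a dense sequence $(f_k)$ in $\FF$ and $c_k>0$ so small that
\[
\lambda=\rho\cdot m+\sum_i\mu^c_{\langle u^i\rangle}+\sum_kc_k\mu^c_{\langle f_k\rangle}
\]
is finite. Then $\lambda$ charges no exceptional set, and $\mu^c_{\langle f\rangle}\ll\lambda$ for all $f\in\FF$. Let $\hat E$ be the disjoint union of $E$ and $W\times(0,1)$. Let $\hat m$ be the finite measure equal to $\lambda$ on $E$ and to $(\omega\cdot\hat J)\otimes d\theta$ on $W\times(0,1)$.

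Define $\hat\FF$ as the set of those $F\in L^2(\hat m)$ for which there is $f\in\FF$, necessarily unique, such that:
\begin{itemize}
\item $F=f$ $\lambda$-a.e.\ on $E$;
\item for $\hat J$-a.e.\ $(x,y)$ the function $F(x,y,\cdot)$ belongs to $H^1(0,1)$ and has boundary values $f(x)$ and $f(y)$;
\item $\partial_\theta F\in L^2(\hat J\otimes d\theta)$.
\end{itemize}
Put
\[
\hat\Gamma(F)=\frac{d\mu^c_{\langle f\rangle}}{d\lambda}\ \mbox{ on }E,\qquad\hat\Gamma(F)=\frac{2(\partial_\theta F)^2}\omega\ \mbox{ on }W\times(0,1),\qquad\hat\EE(F)=\frac12\int\hat\Gamma(F)\,d\hat m.
\]
By \eqref{eq5.1}, $\hat\EE(F)\ge\EE_1(f)$. For bounded $g\in\FF$ let $\hat g$ be its extension which is affine in $\theta$. Then $\hat g\in\hat\FF$ and
\begin{equation}
\label{eq5.2}
\hat\EE(\hat g,F)=\EE_1(g,f),\quad F\in\hat\FF.
\end{equation}

Let us check that this is a local structure. The space $\hat\FF$ contains the functions $\fch_C(x,y)\phi(\theta)$ with $\hat J(C)<\infty$ and $\phi\in C_c^\infty(0,1)$, extended by zero to $E$. It also contains $\hat g$ for $g\in\FF\cap C_c(E)$. Hence it is dense in $L^2(\hat m)$. If $(F_n)$ is an $\hat\EE_1$-Cauchy sequence, then the corresponding functions on $E$ converge in $\FF$. Along a subsequence they converge q.e., hence $\lambda$-a.e.\ and at both ends of $\hat J$-a.e.\ interval. Along a further subsequence, $F_n(x,y,\cdot)$ converges in $H^1(0,1)$ for $\hat J$-a.e.\ $(x,y)$. It follows that $\hat\EE$ is closed. Properties (b), (c) and the Markov property hold because they hold for $\mu^c$ and in $H^1(0,1)$. Finally, if $\hat\EE(F)=0$, then $f=0$ and $\partial_\theta F=0$, so $F=0$.

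By the choice of $\lambda$ and $\omega$ we have $\hat\Gamma(\hat u^i)\le1$. Moreover $\nu_u\le\hat m$, and the matrix $[\hat\Gamma(\hat u^i,\hat u^j)]$ is invertible $\nu_u$-a.e. Let $\hat P_t=e^{t\hat L}$ be the semigroup of $\hat\EE$. By Proposition \ref{prop4.3}, the measures
\[
\hat\Lambda_t(U\times B)=\int\hat P_t\fch_U\cdot\fch_B(u)\,d\nu_u,\qquad U\subset\hat E,\ B\subset\BR^d,
\]
are absolutely continuous with respect to $\hat m\otimes\ell$.

Let $\chi=d(\rho\cdot m)/d\hat m$, so that $0\le\chi\le1$. For a Borel set $U\subset E$ put $g=R_1(\rho\fch_U)$. By \eqref{eq5.2}, $-\hat L\hat g=\chi\fch_U$. Since $\hat L$ is injective, $\hat P_t\hat g\to0$ as $t\to\infty$, and so $\hat g=\int_0^\infty\hat P_t(\chi\fch_U)\,dt$. Integrating against $\fch_B(u)\cdot\nu_u$ we get
\[
\int_K\rho(x)\,\Lambda(dx,dy)=\int_0^\infty\!\!\int_K\chi(x)\,\hat\Lambda_t(dx,dy)\,dt
\]
for $K=U\times B$. By the monotone class theorem this holds for all Borel $K\subset E\times\BR^d$. If $(m\otimes\ell)(K)=0$, then $\chi\fch_K=0$ $\hat m\otimes\ell$-a.e. The right-hand side then vanishes, so $\Lambda(K)=0$.
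\end{proof}

Lemma \ref{lem5.1} concerns the resolvent. To reach fixed times we reverse the direction of time and start the process from the level sets of $u$.

\begin{theorem}
\label{th5.2}
Let $(\EE,\FF)$ be a symmetric regular Dirichlet form, $d\ge1$ and $u\in\FF^d$.
\begin{enumerate}
\item[(i)] There is a kernel of finite measures $\nu^y$, $y\in\BR^d$, such that $\nu^y$ is carried by $\{u=y\}$ and $\nu_u=\int\nu^y\,dy$. For a.e.\ $y$ we have $\nu^yP_t\ll m$ for all $t>0$.
\item[(ii)] There is a properly exceptional set $N$ such that for every $x\in E\setminus N$, every $t>0$ and every Borel set $B\subset\BR^d$ with $\ell(B)=0$,
\[
\BP_x\big(X_t\in S_u,\ u(X_t)\in B\big)=0,\qquad\BE_x\int_0^\infty\fch_B(u(X_s))\,dA^{\nu_u}_s=0.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
(i) Since $R_11>0$ on $E$, Lemma \ref{lem5.1} with $U=E$ gives \eqref{eq1.5}. The kernel $(\nu^y)$ now exists by the disintegration theorem, and $\Lambda(dx,dy)=\nu^yR_1(dx)\,dy$. By Lemma \ref{lem5.1}, $\nu^yR_1\ll m$ for a.e.\ $y$. It remains to apply Lemma \ref{lem2.1}(ii).

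(ii) Put $K_t(x,B)=\BP_x(X_t\in S_u,\,u(X_t)\in B)$. By symmetry, $m(dx)K_t(x,dy)$ is the image of the measure $\fch_{S_u}(z)\,m(dz)$ under the kernel $P_t(z,dx)\delta_{u(z)}(dy)$. By \eqref{eq2.3} it is absolutely continuous with respect to the image of $\nu_u$ under the same kernel. The latter is $\nu^yP_t(dx)\,dy$, which by (i) is absolutely continuous with respect to $m\otimes\ell$. Next put
\[
K(x,B)=\BE_x\int_0^\infty e^{-s}\fch_B(u(X_s))\,dA^{\nu_u}_s.
\]
By \eqref{eq2.6}, $m(dx)K(x,dy)=\Lambda(dx,dy)$.

Consequently, there is a Borel $m$-null set $N_0$ such that for $x\notin N_0$ the measures $K(x,\cdot)$ and $K_s(x,\cdot)$, with $s>0$ rational, are absolutely continuous. By Lemma \ref{lem2.1}(i) there is a properly exceptional set $N$, containing the exceptional set of $A^{\nu_u}$, such that $P_r(x,N_0)=0$ for all $r>0$ and $x\notin N$. Let $x\notin N$, $t>0$ and $\ell(B)=0$. For rational $s\in(0,t)$ the Markov property gives
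\[
K_t(x,B)=\int K_s(z,B)\,P_{t-s}(x,dz)=0
\]
and
\[
\BE_x\int_s^\infty e^{-r}\fch_B(u(X_r))\,dA^{\nu_u}_r=e^{-s}\int K(z,B)\,P_s(x,dz)=0.
\]
Letting $s\to0$ in the last formula completes the proof.
\end{proof}

\begin{corollary}
\label{cor5.3}
Assume that $m(E\setminus S_u)=0$. Then for q.e.\ $x$ and all $0<t_1<\dots<t_k$ the law of $(u(X_{t_1}),\dots,u(X_{t_k}))$ under $\BP_x(\,\cdot\,;t_k<\zeta)$ has a density on $\BR^{dk}$.
\end{corollary}
\begin{proof}
By Lemma \ref{lem2.1}(i) we may enlarge $N$ so that $P_t(x,E\setminus S_u)=0$ for all $t>0$ and $x\notin N$. This settles the case $k=1$. Since $X$ does not visit $N$, the conditional law of $u(X_{t_k})$ on $\{t_k<\zeta\}$, given the path up to time $t_{k-1}$, is absolutely continuous. The assertion follows by induction and Fubini's theorem.
\end{proof}

\begin{theorem}
\label{th5.4}
Suppose that $E$ is covered, up to an $m$-null set, by Borel sets $E_k$, $k\ge1$. Suppose also that for each $k$ there is $u_k\in\FF^{d_k}$ which is one-to-one on $E_k$ and satisfies $E_k\subset S_{u_k}$. Then there is a properly exceptional set $N$ such that $P_t(x,\cdot)\ll m$ for all $x\in E\setminus N$ and $t>0$.
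\end{theorem}
\begin{proof}
Let $M=\{x:R_1(x,\cdot)\not\ll m\}$. We apply Theorem \ref{th5.2}(i) to $u=u_k$. The measure $\fch_{E_k}\cdot\nu^y$ is either zero or a multiple of a Dirac mass, and $(\fch_{E_k}\cdot\nu^y)R_1\ll m$ for a.e.\ $y$. Hence $\nu^y(M\cap E_k)=0$ for a.e.\ $y$, and so $\nu_u(M\cap E_k)=0$. By \eqref{eq2.3}, $m(M\cap E_k)=0$. Thus $m(M)=0$.

By Lemma \ref{lem2.1}(ii), $P_s(z,\cdot)\ll m$ for $z\notin M$ and $s>0$. By Lemma \ref{lem2.1}(i), for q.e.\ $x$ we have $P_s(x,M)=0$ for all $s>0$. The theorem now follows from the identity $P_t=P_{t/2}P_{t/2}$.
\end{proof}

\section{Reconstruction formula without the absolute continuity condition}
\label{sec6}

In this section $\EE$ is transient and $R=R_0$. By a {\em weight} we mean a Borel function $\rho\ge0$ such that $\rho>0$ a.e., $\int\rho\,dm=1$ and $R\rho$ is bounded. Weights exist. Indeed, there is a strictly positive $f\in L^1$ with $Rf<\infty$ a.e., and $R(f\fch_{\{Rf\le k\}})\le k$ by the maximum principle. We fix a weight $\rho$ and write $\BP,\BE$ for $\BP_{\rho\cdot m},\BE_{\rho\cdot m}$. We set $X_\infty=\partial$ and $P_Vf(x)=\BE_xf(X_{\tau_V})$, where $\tau_V=\inf\{t>0:X_t\notin V\}$. Every bounded signed measure has a decomposition $\mu=\mu_d+\mu_c$, in which $\mu_d$ charges no exceptional set and $\mu_c$ is carried by one.

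\begin{definition}
A bounded signed Borel measure $\mu$ is {\em admissible} if $|\mu|R\ll m$.
\end{definition}

Let $\eta\ge0$ be admissible. By Lemma \ref{lem2.1}(ii), $\eta P_t=f_t\cdot m$ for some $f_t\ge0$, and $(Rf_t,\phi)=\int P_tR\phi\,d\eta$ for $\phi\ge0$. The excessive functions $Rf_{1/k}$ therefore increase a.e., and hence q.e. Their limit $R\eta$ satisfies
\begin{equation}
\label{eq6.1}
(R\eta,\phi)=\int R\phi\,d\eta,\qquad\phi\ge0,
\end{equation}
and $R\eta(X)$ is a right continuous supermartingale under $\BP$. Identity \eqref{eq6.1} says that $R\eta$ solves $-Lw=\eta$ in the sense of duality. Conversely, the existence of a function satisfying \eqref{eq6.1} forces $\eta$ to be admissible. For admissible signed $\mu$ we put $R\mu=R\mu^+-R\mu^-$, which is defined q.e.

In the setting of Theorem \ref{th5.4} every bounded measure with $|\mu|(N)=0$ is admissible. In any transient Dirichlet space, almost all the measures $\nu^y$ of Theorem \ref{th5.2} are admissible.

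\begin{lemma}
\label{lem6.2}
Let $K$ be a compact exceptional set and let $\sigma_k$ be the hitting times of compact neighbourhoods of $K$ which decrease to $K$. Then $\sigma_k\to\infty$ $\BP$-a.s., and for every admissible $\eta\ge0$,
\[
\lim_{k\to\infty}\BE\,R\eta(X_{\sigma_k})=\int_KR\rho\,d\eta.
\]
\end{lemma}
\begin{proof}
Put $H_kf(x)=\BE_xf(X_{\sigma_k})$. Dynkin's formula and the symmetry of the process killed at $\sigma_k$ (see \cite[Lemma 4.1.3]{FOT}) give Hunt's switching identity $(\rho,H_kRf)=(f,H_kR\rho)$ for $f\ge0$. Take $f=f_{1/n}$ and let $n\to\infty$. Since $H_kR\rho$ is excessive, we get
\[
\BE\,R\eta(X_{\sigma_k})=\int H_kR\rho\,d\eta=\BE_\eta\int_{\sigma_k}^\infty\rho(X_t)\,dt.
\]
On $\{X_0\in K\}$ we have $\sigma_k=0$. On $\{X_0\notin K\}$ we have $\sigma:=\lim\sigma_k>0$, and by quasi-left continuity $X_\sigma\in K$ a.s.\ if $\sigma<\infty$. But $\eta P_t\ll m$ for $t>0$, so $\BP_\eta$-a.s.\ the set $K$ is not visited at positive times. Hence $\sigma=\infty$ $\BP_\eta$-a.s.\ on $\{X_0\notin K\}$, and the formula follows by dominated convergence. The choice $\eta=\rho\cdot m$ gives the first assertion.
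\end{proof}

Under \eqref{eq1.3} the following theorem is due to Klimsiak and Rozkosz \cite{KR}.

\begin{theorem}
\label{th6.3}
Let $\mu$ be admissible and $w=R\mu$. Then \eqref{eq1.2} holds with the supremum taken over all open sets $V\subset E$. Moreover, $\mu_c=0$ if and only if $w(X)$ is of class {\rm(D)} under $\BP$.
\end{theorem}
\begin{proof}
Let $A$ be the additive functional of $|\mu_d|$. By \eqref{eq2.6} and \eqref{eq6.1}, $\BE A_\infty<\infty$ and $R|\mu_d|(x)=\BE_xA_\infty$ for a.e.\ $x$, hence for q.e.\ $x$. Since $(|w|-n)^+\le R|\mu_c|+(R|\mu_d|-n)^+$, optional stopping and Jensen's inequality show that for every stopping time $\tau$,
\begin{equation}
\label{eq6.2}
\BE(|w|-n)^+(X_\tau)\le\int R\rho\,d|\mu_c|+\BE(A_\infty-n)^+.
\end{equation}
The last term tends to zero as $n\to\infty$.

Let $K^+,K^-$ be disjoint compact exceptional sets such that $\mu\ge0$ on $K^+$ and $\mu\le0$ on $K^-$, and put $K=K^+\cup K^-$. Let $\sigma_k^\pm$ be the hitting times of Lemma \ref{lem6.2} for $K^\pm$. Then $\sigma_k=\sigma_k^+\wedge\sigma_k^-$ are such times for $K$. Put $w_\pm=R(\fch_{K^\pm}\cdot|\mu|)$ and $w_0=R(\fch_{E\setminus K}\cdot|\mu|)$. Since $|w|\ge w_++w_--2(w_+\wedge w_-)-w_0$ q.e., we have
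\[
|w|(X_{\sigma_k})\ge(w_++w_--w_0)(X_{\sigma_k})-2w_-(X_{\sigma_k^+})-2w_+(X_{\sigma_k^-})\quad\BP\mbox{-a.s.}
\]
By Lemma \ref{lem6.2} the expectation of the right-hand side tends to $\int_KR\rho\,d|\mu_c|$. The nonnegative supermartingale $R|\mu|(X_t)$ has expectation $\int P_tR\rho\,d|\mu|\to0$, so it tends to zero a.s. Hence $\BE(|w|\wedge n)(X_{\sigma_k})\to0$ as $k\to\infty$. As $\sigma_k$ is the hitting time of a closed set, it follows that for every $n$,
\[
\sup_V\BE(|w|-n)^+(X_{\tau_V})\ge\int_KR\rho\,d|\mu_c|.
\]
By inner regularity we may replace $K$ by $E$. Together with \eqref{eq6.2} this proves \eqref{eq1.2}, and also the same formula with the supremum over all stopping times. The second assertion follows because $R\rho>0$ $|\mu|$-a.e.\ by admissibility.
\end{proof}

\section{Examples and additional remarks}
\label{sec7}

\begin{example}
\label{ex7.1}
(Integro-differential operators). Let $E=D$ be an open subset of $\BR^d$ and let $m$ be any Radon measure of full support. Assume that $C_c^\infty(D)\subset\FF$ and
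\[
\mu^c_{\langle f\rangle}\ge(a\nabla f\cdot\nabla f)\cdot m,\quad f\in C_c^\infty(D),
\]
for a Borel field $a$ of symmetric matrices which are positive definite $m$-a.e. Exhaust $D$ by relatively compact open sets $D_k$, and take $u_k\in C_c^\infty(D)^d$ equal to the identity on $D_k$. Then $m(D_k\setminus S_{u_k})=0$, so Theorem \ref{th5.4} applies with $E_k=D_k\cap S_{u_k}$. This proves \eqref{eq1.6}. If $\EE$ is transient, then for every bounded measure $\mu$ with $|\mu|(N)=0$ the equation $-Lw=\mu$ has a duality solution which is a function, and this solution satisfies \eqref{eq1.2}. The same argument works on manifolds.
\end{example}

\begin{example}
\label{ex7.2}
(The exceptional set cannot be removed). Let $D$ be the unit ball of $\BR^d$, $d\ge3$, let $m=\ell$, and let $\EE$ be the closure of $\frac12\int|x|^2|\nabla f|^2\,dx$, $f\in C_c^\infty(D)$. Here $a$ is bounded and $a^{-1}$ is integrable. For a.e.\ starting point, $\log|X_t|$ is a Brownian motion with drift $d/2$ killed at $0$. Hence for every $r>0$ there is a function $\phi$ with $\phi(x)\to1$ as $x\to0$ such that for each $s\le1$ we have $\BP_x(|X_s|<r)\ge\phi(x)\ge0$ for a.e.\ $x$.

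Suppose that some Hunt process associated with $\EE$ satisfies \eqref{eq1.3} at $x=0$. Then $\BP_0(|X_1|<r)\ge\BE_0\phi(X_t)$ for $t\in(0,1)$, and the right-hand side tends to $1$ as $t\to0$. Thus $X_1=0$ $\BP_0$-a.s., which is a contradiction.
\end{example}

\begin{example}
(Infinite dimensions). Corollary \ref{cor5.3} is invariant under quasi-homeomorphisms, so it holds for all quasi-regular symmetric Dirichlet forms (see \cite[Theorem 1.4.3]{CF}). Let $E$ be a separable Banach space, $\mathcal H$ a Hilbert space densely and continuously embedded in $E$, and $m$ a probability measure of full support. Assume that the form $\frac12\int|\nabla f|_{\mathcal H}^2\,dm$, defined on smooth bounded cylinder functions, is closable. Its closure is quasi-regular (see \cite[Section IV.4]{MR}) and conservative. For linearly independent $l_1,\dots,l_d\in E^*$ the map $u=(\arctan l_i)_{i\le d}$ has an everywhere invertible carr\'e du champ matrix. Hence $(l_1(X_t),\dots,l_d(X_t))$ has a density for q.e.\ starting point and all $t>0$. No logarithmic derivative of $m$ is required, and $X$ need not solve a stochastic differential equation.
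\end{example}

\begin{remark}
For $d\ge2$ almost all the measures $\nu^y$ are concentrated. To see this, take $\phi_k\in C_c^\infty(\{|y|<1/k\})$ with $\phi_k(0)=1$ and $\|\nabla\phi_k\|_2\to0$. By \eqref{eq5.1},
\[
\int_{\{|y|>1/k\}}\EE_1(\phi_k(u-y))\,dy\le\|\nabla\phi_k\|_2^2\sum_i\EE_1(u^i).
\]
By Fatou's lemma, $\{u=y\}$ has zero capacity for a.e.\ $y$. Thus, by Theorems \ref{th5.2} and \ref{th6.3}, every transient Dirichlet space in which $\nu_u\ne0$ for some $u\in\FF^2$ carries solutions of the Poisson equation which are not of class (D), whether or not it has a Green function.
\end{remark}

\begin{remark}
If $\EE$ has no strongly local part, then $\nu_u=0$ and Theorem \ref{th5.2} is void. For purely nonlocal forms, admissibility in Theorem \ref{th6.3} has to be checked by other means, for example by the Hartman--Wintner condition used in \cite{KR}.
\end{remark}

\end{document}
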